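\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Growth rates of light fields on Kerr]{Detweiler's growth rates and the complete unstable spectrum of a light Klein--Gordon field on Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
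We determine every exponentially growing mode of the Klein--Gordon equation with mass $\mu$ on a Kerr black hole with parameters $0<a<M$, when $M\mu$ is small. The modes are indexed by the quantum numbers of the hydrogen atom. Their growth rates obey the law predicted by Detweiler in 1980, with a relative error $O(M\mu)$ that is uniform in all three quantum numbers. In particular, the largest growth rate is $\frac1{48}aM^7\mu^9(1+O(M\mu))$. The fine and hyperfine structure of the frequencies is obtained as well. The proof rests on approximations of Coulomb waves whose errors are multiplicative and remain small down to the threshold energy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main result}
This article concerns the speed of the superradiant instability of the Klein--Gordon equation
\begin{equation}\label{KG}
(\Box_g-\mu^2)\Psi=0,\qquad \mu>0,
\end{equation}
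outside a Kerr black hole of mass $M$ and angular momentum $aM$, where $0<a<M$. Far from the black hole, gravity acts on $\Psi$ as an attractive Coulomb potential and binds it. The rotating horizon amplifies the small part of the bound wave that tunnels through the centrifugal barrier. The resulting growth rate is the basic input when black hole spins are used to constrain ultralight particles \cite{AD}. In 1980, Detweiler \cite{De} computed it for small $M\mu$ by a formal matching of asymptotic expansions. We prove his formula, and we show that it accounts for all growing modes.

We use Boyer--Lindquist coordinates. As in \cite{SR}, a \emph{growing mode} is a nonzero solution of \eqref{KG} of the form
\[
\Psi=e^{-i\omega t}e^{im\phi}S(\theta)R(r),\qquad \Im\omega>0,\quad m\in\mathbb Z,
\]
which is smooth on the axis and at the future event horizon and has finite energy at infinity. Complex conjugation replaces $(\omega,m)$ by $(-\bar\omega,-m)$, so it is enough to consider $m\geq0$. Put $\alpha=M\mu$ and $\chi=a/M$. For integers $1\leq m\leq\ell<n$, let
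\begin{equation}\label{gamma}
\gamma_{n\ell m}=m\chi\,\frac{2^{4\ell+1}(n+\ell)!}{n^{2\ell+4}(n-\ell-1)!}
\left[\frac{\ell!}{(2\ell)!\,(2\ell+1)!}\right]^2\prod_{j=1}^{\ell}\big(j^2(1-\chi^2)+m^2\chi^2\big).
\end{equation}

\begin{theorem}\label{thm}
For each $\chi\in(0,1)$ there is $\alpha_0>0$ such that the following holds for $0<\alpha\leq\alpha_0$. No growing mode has $m=0$. Up to constant factors, the growing modes with $m\geq1$ are in one-to-one correspondence with the triples of integers $1\leq m\leq\ell<n$. Their frequencies satisfy
\begin{equation}\label{rate}
M\Im\omega_{n\ell m}=\gamma_{n\ell m}\,\alpha^{4\ell+5}\,\big(1+O(\alpha)\big)
\end{equation}
and
\begin{equation}\label{levels}
\frac{\Re\omega_{n\ell m}}{\mu}=1-\frac{\alpha^2}{2n^2}+\frac{\alpha^4}{n^3}\Big(\frac{15}{8n}-\frac{6}{2\ell+1}\Big)
+\frac{4m\chi\,\alpha^5}{n^3\ell(\ell+1)(2\ell+1)}+O\Big(\frac{\alpha^6}{n^3}\Big).
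\end{equation}
The implicit constants depend only on $\chi$, and not on $n$, $\ell$ or $m$.
\end{theorem}

An expansion for fixed quantum numbers cannot identify the fastest mode. Completeness and uniformity make this possible.

\begin{cor}\label{cor}
For $\alpha$ small enough in terms of $\chi$, the supremum of $\Im\omega$ over all growing modes is attained only by the mode $(n,\ell,m)=(2,1,1)$ and its conjugate. It equals
\[
\frac{\chi\,\alpha^9}{48M}\,\big(1+O(\alpha)\big).
\]
\end{cor}

The constant printed in \cite{De} is $1/24$. Later formal computations \cite{Pani,BXZ} found half of this value, and Corollary~\ref{cor} confirms that they are right. Our results are about modes. We do not treat the extremal case $a=M$, nor the asymptotics of general solutions of the Cauchy problem.

\subsection{Prior work}
The instability was proposed by Damour, Deruelle and Ruffini \cite{DDR}. Zouros and Eardley \cite{ZE} estimated its rate for large $\alpha$. Detweiler \cite{De} treated small $\alpha$ by adapting the matching procedure of Starobinsky \cite{St}, and Dolan \cite{Dolan} computed the spectrum numerically. The terms of order $\alpha^4$ and $\alpha^5$ in \eqref{levels} were derived formally in \cite{BCP,BCST}.

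The closest rigorous work is due to Shlapentokh-Rothman \cite{SR}. He constructs time-periodic solutions for special masses $\mu>|am|/(2Mr_+)$, where $r_+$ is the radius of the horizon, and perturbs them into growing modes. For fixed $\chi$ these masses stay away from the regime $\alpha\to0$, and the construction gives neither a count of the modes nor the largest rate. Growing modes on other backgrounds are constructed in \cite{Dold,BH}. In the opposite direction, Whiting \cite{Wh} excluded growing modes for $\mu=0$, and Beyer \cite{Be} did so when $\mu$ is large in terms of $m$. Whiting's transform was recently revisited in \cite{CT,PV,GG}; the last two papers also discuss massive fields at real frequencies. We know of no earlier proof of \eqref{rate}, even for a single mode, and of no earlier proof that the hydrogenic modes are the only growing ones.

Our method shares its emphasis on threshold-uniform estimates with the work of Black, Toprak, Vergara and Zou \cite{BTVZ} on dispersion for the repulsive Coulomb Hamiltonian. They diagonalize the radial operator by Whittaker functions and approximate these uniformly as the energy tends to the threshold. To do so they divide the half-line into zones, compare the wave with a model solution in each zone after a Liouville--Green change of variables, and solve the connection problems between zones. Their errors are multiplicative, so the approximation stays accurate in the classically forbidden region, where the wave is exponentially small. This is exactly what a tunneling rate requires. Related threshold analysis is used for decay with attractive Coulomb potentials in \cite{HT,GJZ}, and for massive fields on non-rotating black holes in \cite{PSV,SV}.

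\subsection{Overview of the proof}\label{overview}
By scaling we take $M=1$, so that $\alpha=\mu$ and $\chi=a$. Let
\[
b=\sqrt{1-a^2},\qquad x=r-1,\qquad \Delta=x^2-b^2,\qquad \kappa=\sqrt{\mu^2-\omega^2},\quad\Re\kappa>0 .
\]
The horizon is at $x=b$. Equation \eqref{KG} separates into
\begin{gather}
-\frac1{\sin\theta}(\sin\theta\,S')'+\Big(\frac{m^2}{\sin^2\theta}+a^2\kappa^2\cos^2\theta\Big)S=\Lambda S,\label{ang}\\
\Delta(\Delta R')'=VR,\qquad V=\Delta\,(\Lambda+\kappa^2r^2-2\omega^2r)-K^2,\qquad K=2\omega r-am,\label{rad}
\end{gather}
see \cite[\S2]{SR}. We write $K=2\omega x+K_0$ and $K_\pm=K_0\pm2\omega b$. For $\Im\omega\geq0$, regularity at the horizon means that $R$ is a multiple of the Frobenius solution
\begin{equation}\label{hor}
h(x)=\Big(\frac{x-b}{2b}\Big)^{-iK_+/(2b)}\big(1+O(x-b)\big),
\end{equation}
whose last factor is analytic at $x=b$. The function $h$ depends holomorphically on $\omega$ and $\Lambda$. At infinity the relevant parameters are
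\[
Z=\mu^2-2\kappa^2,\qquad \nu=Z/\kappa .
\]
In closed subsectors of $|\arg(\kappa x)|<\pi/2$, equation \eqref{rad} has solutions $e^{\mp\kappa x}x^{\pm\nu-1}(1+O(1/x))$, see \cite[\S2.7(ii)]{NIST}. Thus $h$ gives a mode if and only if it decays as $x\to+\infty$, or equivalently along the ray $\kappa x>0$.

The first step is Proposition~\ref{apriori}, which extends Whiting's argument to massive fields. It shows that every growing mode has $m\Re\omega>0$ and
\begin{equation}\label{small}
|\omega|\leq2\mu,\qquad|\kappa|\leq2\mu .
\end{equation}
In this range the operator in \eqref{ang} differs by at most $|\kappa|^2$ in norm from a self-adjoint operator with simple eigenvalues $\ell(\ell+1)$, $\ell\geq m$. For small $\mu$, its spectrum therefore consists of simple eigenvalues $\Lambda_\ell$. These are holomorphic in $\kappa^2$, real for real $\kappa^2$, and satisfy $|\Lambda_\ell-\ell(\ell+1)|\leq|\kappa|^2$. This defines the index $\ell$.

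It remains to study \eqref{rad} with $\Lambda=\Lambda_\ell$. We cut it at a radius $\rho$ inside the centrifugal barrier. The modes will have $\nu\approx n$ and $\kappa\approx\mu^2/n$, and for them we take $\rho\approx\ell/\mu$. In the \emph{horizon zone} $x\leq\rho$ we compare $h$ with a hypergeometric function. This zone contains a turning point whose position depends on $m/\ell$. We cross it by proving that $|h|$ is monotone.

In the \emph{Coulomb zone} $|x|\geq\rho$ we use the Liouville--Green variable $\tau=\log(\kappa x)$ of Langer \cite{La}. In this variable \eqref{rad} differs from the Coulomb equation by a small \emph{bounded} potential. Expanding in Coulomb waves, we bound the inverse of the Coulomb operator by $C/\ell$ whenever $\nu$ stays away from the integers $n>\ell$. This replaces the Airy analysis of \cite{BTVZ} and is uniform in both $n$ and $\ell$. The connection problem then becomes one scalar equation,
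\[
\nu-\nu_*=A\,f(\nu).
\]
Here $\nu_*$ is real and close to $n$, the number $A$ measures the normalized Coulomb wave at $\rho$, and $\Im f$ measures the flux leaving the horizon. Both $A$ and $\Im f$ are extremely small for large $\ell$, and we compute each with relative error $O(\mu)$.

\begin{rmk}
No frequency is lost by considering only separated solutions. For every $\kappa$, the Riesz projections of the operator in \eqref{ang} form a complete system \cite[\S V.4.5]{Ka}, and its eigenspaces are one-dimensional. Given a nonzero solution $e^{-i\omega t+im\phi}u(r,\theta)$, apply a projection that does not annihilate $u$, and then the highest power of the associated nilpotent that does not annihilate the result. This gives a separated solution with the same boundary behavior.
\end{rmk}

\subsection{Notation and conventions}
The following conventions hold from now on.
\begin{itemize}
\item Constants in $\les$ and $O(\cdot)$ depend only on $a$. Except in the appendix, $\mu$ is small in terms of $a$.
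\item In Sections~\ref{sec:hor} and~\ref{sec:cou} we assume \eqref{small}, $\Re\kappa>0$, $1\leq m\leq\ell$ and $\Lambda=\Lambda_\ell$. We set $\lambda=\ell+\frac12$.
\item A radius $\rho$ is \emph{admissible} if $\ell\mu^{-1/2}\leq\rho\leq2\ell/\mu$ and $|\kappa|\rho\leq2\ell\mu^{1/2}$. In that case
\begin{equation}\label{adm}
\mu^2\rho+|\kappa|^2\rho^2\les\mu\ell^2,\qquad \mu^2\les\ell^2/\rho^2\leq\mu .
\end{equation}
\item $\|\cdot\|$ is the norm of $L^2(\R)$ or its operator norm, and $f\otimes g$ is the operator $u\mapsto f\int gu$.
\item If $z'=F-\beta z$ and $\Re\beta>0$ on $[s_0,s]$, then
\begin{equation}\label{damp}
|z(s)|\leq\max\Big\{|z(s_0)|,\ \sup_{[s_0,s]}\frac{|F|}{\Re\beta}\Big\},
\end{equation}
because $|z|$ decreases wherever it exceeds the supremum. The point $s_0$ may be a singular endpoint at which $z$ has a limit. In Riccati equations $\beta$ contains $z$, and we combine \eqref{damp} with a continuity argument. The resulting bound on a logarithmic derivative also excludes zeros of the solution.
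\end{itemize}

\subsection{Organization of the paper}
Sections~\ref{sec:hor} and~\ref{sec:cou} treat the horizon zone and the Coulomb zone. Section~\ref{sec:proof} connects them and proves Theorem~\ref{thm} and Corollary~\ref{cor}. The a priori bound \eqref{small} is proved in the appendix.

\section{Eigenfunction approximation: the horizon zone}\label{sec:hor}

In this section we describe the solution $h$ at an admissible radius. What is needed later is the change of variables in Lemma~\ref{LG} and the connection data in Corollary~\ref{data}.

\subsection{Hypergeometric approximation: $b<x\leq\rho$}
Our model for $V$ is
\[
V_0=\big(\ell(\ell+1)+4\omega^2\big)\Delta-K^2=\ell(\ell+1)\Delta-4\omega K_0x-K_0^2-4\omega^2b^2 .
\]
It retains all terms that contain $m$, as in the expansions of \cite{MST}. Consequently
\begin{equation}\label{VV0}
|V-V_0|\les\Delta\,(\mu^2x+|\kappa|^2x^2),\qquad x\geq b .
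\end{equation}
Let $h_0$ be the solution of $\Delta(\Delta h_0')'=V_0h_0$ normalized as in \eqref{hor}. Put $Y=\Delta h'/h$ and $Y_0=\Delta h_0'/h_0$. Both functions are analytic at $x=b$, where they equal $-iK_+$, and
\begin{equation}\label{ric}
\Delta Y'=V-Y^2,\qquad\Delta Y_0'=V_0-Y_0^2 .
\end{equation}
The next lemma shows that $|h|$ increases. For real potentials, statements of this kind go back to Hartman \cite{Ha}.

\begin{lemma}\label{mono}
Let $\Im\omega\geq0$ and let $\rho$ be admissible. Then $h$ has no zeros in $(b,\rho]$, $h_0$ has no zeros in $(b,\infty)$, and on these intervals
\[
\Re Y>0,\quad|Y-\ell x|\les\ell(1+\mu x),\qquad\qquad\Re Y_0>0,\quad|Y_0-\ell x|\les\ell .
\]
In particular, there is $X=X(a)\geq2$ such that $\Re Y$ and $\Re Y_0$ are at least $\ell x/2$ on $[X,\rho]$.
\end{lemma}

\begin{proof}
We give the proof for $h$. A dot denotes $\Delta\partial_x$. Write $V=p+iq$ with $p,q$ real, and set
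\[
N=|h|^2,\qquad P=\dot N=2N\Re Y,\qquad J=\Im(\bar h\dot h)=N\Im Y .
\]
By \eqref{rad},
\begin{equation}\label{Vpoly}
V-\ell(\ell+1)\Delta+a^2m^2\ \text{ is a polynomial of degree at most $4$ with coefficients $O(\mu\ell)$.}
\end{equation}

We first check that $P>0$ just to the right of $b$. If $\Im\omega>0$, this holds because $\Re Y(b)=\Im K_+>0$. If $\omega$ is real, then $\Re Y(b)=0$ and \eqref{ric} gives $Y'(b)=V'(b)/(2b-2iK_+)$. This number has positive real part, since $V'(b)>0$ by \eqref{Vpoly}.

Let $(b,x_*)$ be the largest interval of this form in $(b,\rho)$ on which $P>0$. Since $N$ increases there, $h\neq0$ on $(b,x_*]$. The function $D=Y-\ell x$ satisfies $|D(b)|\les\ell$ and
\[
\dot D=(V-\ell\Delta-\ell^2x^2)-(Y+\ell x)D .
\]
We have $V_0-\ell\Delta-\ell^2x^2=O(\ell^2x)$, and $V-V_0=O(\mu\ell^2x^2)$ by \eqref{VV0} and \eqref{adm}. Since $\Re(Y+\ell x)\geq\ell x$, estimate \eqref{damp} gives $|D|\leq C\ell(1+\mu x)$ on $(b,x_*]$, with $C=C(a)\geq1$. Take $X=4C$ and $\mu\leq1/X$. Then $\Re Y\geq\ell x/2$ at every point of $(b,x_*]$ with $x\geq X$.

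It remains to exclude $P(x_*)=0$, and we now know that this would force $x_*\leq X$. From $\ddot h=Vh$ we get $\dot J=qN$, $\dot P=2|\dot h|^2+2pN$ and $(|\dot h|^2)^{\textstyle\cdot}=pP+2qJ$. Hence
\[
\ddot P=4pP+g,\qquad g=2\dot pN+4qJ,\qquad \dot g=2\ddot pN+2\dot pP+4\dot qJ+4q^2N .
\]
On $(b,X]$, \eqref{Vpoly} gives $\dot p>0$, $\ddot p\gtrsim\ell^2\Delta$ and $|\dot q|\les\mu\ell\Delta$. The bound on $D$ gives $|J|\les\ell N$. Therefore $\dot g>0$ on $(b,x_*)$ when $\mu$ is small. The function
\[
L=\tfrac12\dot P^2-2pP^2-gP
\]
then satisfies $\dot L=-2\dot pP^2-\dot gP<0$ on $(b,x_*)$. By \eqref{hor}, $N$ is a nonnegative power of $x-b$ times an analytic function, so $L\to0$ as $x\to b$. Thus $L(x_*)<0$, which is incompatible with $P(x_*)=0$.

For $h_0$ the term $V-V_0$ is absent, and the same proof applies on $(b,\infty)$.
\end{proof}

\begin{prop}\label{amp}
Suppose that $\omega$ is real, $|\kappa|\leq2\mu^2/\ell$ and $\ell/(2\mu)\leq\rho\leq2\ell/\mu$. Then
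\[
|h(\rho)|^2=c_{\ell m}\,\rho^{2\ell}\,(1+O(\mu)),\qquad
c_{\ell m}=\Big(\frac{(2\ell)!}{2^\ell\,\ell!}\Big)^2\prod_{j=1}^\ell\frac1{j^2b^2+a^2m^2}.
\]
\end{prop}

\begin{proof}
The radius $\rho$ is admissible, and now $|V-V_0|\les\mu^2x\Delta$ on $(b,\rho]$. The difference $z=Y-Y_0$ vanishes at $b$ and solves $\Delta z'=V-V_0-(Y+Y_0)z$. Since $\Re(Y+Y_0)>0$, we have $|z|\les\mu^2(x-b)$ on $(b,X]$. On $[X,\rho]$, Lemma~\ref{mono} and \eqref{damp} give $|z|\les\mu^2(1+x^2/\ell)$. It follows that
\[
\Big|\log\frac{h(\rho)}{h_0(\rho)}\Big|\leq\int_b^\rho\frac{|z|}{\Delta}\,dx\les\mu^2\Big(1+\frac\rho\ell\Big)\les\mu .
\]
Lemma~\ref{mono} also gives $h_0'/h_0-\ell/x=O(\ell/x^2)$ for $x\geq2$. Integrating from $\rho$ to $\infty$ and using $\ell/\rho\leq2\mu$, we obtain
\[
|h(\rho)|=\rho^\ell\,(1+O(\mu))\lim_{x\to\infty}x^{-\ell}|h_0(x)| .
\]

The model equation has regular singular points at $\pm b$ and $\infty$ only. With $u=(x-b)/(2b)$, its solution $h_0$ is
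\[
h_0=u^{-iK_+/(2b)}(1+u)^{iK_-/(2b)}\,{}_2F_1\big(-\ell-2i\omega,\ \ell+1-2i\omega;\ 1-iK_+/b;\ -u\big).
\]
The formulas of Pfaff and Gauss \cite[(15.8.1), (15.4.20)]{NIST} yield
\[
\lim_{x\to\infty}x^{-\ell}|h_0(x)|=\frac{(2\ell)!}{(2b)^\ell}\,
\frac{|\Gamma(1-iK_+/b)|}{|\Gamma(\ell+1-2i\omega)|\,|\Gamma(\ell+1-iK_0/b)|}.
\]
For integers $j\geq1$ and real $s$ we have $\big|\partial_s\log|\Gamma(j+is)|\big|=\sum_{k\geq j}|s|/(k^2+s^2)\leq\pi/2$. Setting $\omega=0$ in the three Gamma functions therefore changes the limit by a factor $1+O(\mu)$. The resulting value is $c_{\ell m}^{1/2}$.
\end{proof}

\subsection{The Liouville--Green variable: $|x|\gg1$}
We continue the solutions of \eqref{rad} analytically to the region $|x|\geq2$, $\Re x\geq0$.

\begin{lemma}\label{LG}
The substitution $v=(\Delta/x)^{1/2}R$ transforms \eqref{rad} into
\begin{equation}\label{langer}
(x\partial_x)^2v=\big(\lambda^2-2Zx+\kappa^2x^2+W(x)\big)v .
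\end{equation}
The function $W$ is holomorphic in $x$ and $\omega$, and real when both are real. For $|x|\geq2$,
\begin{equation}\label{W}
W(x)=-6\omega^2+\frac{4am\omega}{x}+O\Big(|\kappa|^2+\mu^4+\frac{\ell^2}{|x|^2}\Big).
\end{equation}
In particular, $|W(x)|\les\ell^2/\rho^2$ if $\rho$ is admissible and $|x|\geq\rho/3$.
\end{lemma}

\begin{proof}
The function $u=\Delta^{1/2}R$ solves $u''=(V-b^2)\Delta^{-2}u$. Hence the coefficient in \eqref{langer} is
\[
\frac14+\frac{x^2}{\Delta}\big(\Lambda+\kappa^2x^2-2Zx+\kappa^2-2\omega^2\big)-\frac{x^2}{\Delta^2}\big((2\omega x+K_0)^2+b^2\big).
\]
Now use $x^2/\Delta=1+O(|x|^{-2})$, $K_0=2\omega-am$ and $\mu^2/|x|\leq\mu^4+|x|^{-2}$.
\end{proof}

\begin{cor}\label{data}
Let $v=(\Delta/x)^{1/2}h$ and $\eta=xv'/v$. If $\Im\omega\geq0$, $\rho$ is admissible and $|\vartheta|\leq\pi/2$, then $v(\rho e^{i\vartheta})\neq0$ and
\begin{equation}\label{eta}
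|\eta(\rho e^{i\vartheta})-\lambda|\les\ell/\rho+\mu\ell .
\end{equation}
Under the hypotheses of Proposition~\ref{amp},
\begin{equation}\label{flux}
\Im\eta(\rho)=\frac{am}{c_{\ell m}}\,\rho^{-2\ell-1}\,(1+O(\mu)).
\end{equation}
\end{cor}

\begin{proof}
We have $\eta=(xY+x^2)/\Delta-\frac12$. By Lemma~\ref{mono}, $D=\eta-\lambda$ is $O(\ell/\rho+\mu\ell)$ at $x=\rho e^{-1}$. Follow the spiral $x=\rho e^{-1+(1+i\vartheta)s}$, $0\leq s\leq1$. By \eqref{langer} and \eqref{adm},
\[
\frac{dD}{ds}=O(\mu\ell^2)-(1+i\vartheta)(2\lambda+D)\,D .
\]
The real part of $(1+i\vartheta)(2\lambda+D)$ is at least $\lambda$ while $|D|\leq\lambda/2$. Thus \eqref{damp} proves \eqref{eta}.

For real $\omega$ the flux $J=|h|^2\Im Y$ is constant. By \eqref{hor} it equals $-K_+=am(1+O(\mu))$. Hence $\Im\eta(\rho)=-K_+\rho\,\Delta(\rho)^{-1}|h(\rho)|^{-2}$, and Proposition~\ref{amp} gives \eqref{flux}.
\end{proof}

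\section{Eigenfunction approximation: the Coulomb zone}\label{sec:cou}

On the ray $\kappa x>0$ we write $\kappa x=y=e^\tau$. In this section and the next, primes on functions of $\tau$ denote $\tau$-derivatives, and integrals are taken with respect to $d\tau$. Without $W$, equation \eqref{langer} becomes $H_\nu v=0$, where
\[
H_\nu=-\partial_\tau^2+\lambda^2-2\nu y+y^2 .
\]
We regard $H_\nu$ as a bounded map from $\cQ=\{u\in H^1(\R):yu\in L^2\}$ to its dual $\cQ^*$. Our goal is Proposition~\ref{pole}, which describes the perturbed Green's function near each hydrogenic level.

\subsection{Coulomb waves}
For real $\nu$, the operator $H_\nu-\lambda^2$ is the Morse Hamiltonian \cite{Mo}. The spectrum of $H_\nu$ in $L^2(\R)$ consists of $[\lambda^2,\infty)$ and the eigenvalues
\begin{equation}\label{morse}
\lambda^2-(\nu-j-\tfrac12)^2,\qquad j\in\mathbb Z,\quad0\leq j<\nu-\tfrac12 .
\end{equation}
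For an integer $n>\ell$, the kernel of $H_n$ is spanned by the Coulomb wave
\[
\vp_n=\Big(\frac{2\lambda\,(n-\ell-1)!}{(n+\ell)!}\Big)^{1/2}(2y)^\lambda e^{-y}L^{(2\lambda)}_{n-\ell-1}(2y).
\]
We use three classical facts about these Laguerre functions, see \cite[Ch.~18]{NIST}. The functions $(y/\lambda)^{1/2}\vp_n$, $n>\ell$, form an orthonormal basis of $L^2(\R)$. Each $\vp_n$ has $\|\vp_n\|=1$. Finally,
\begin{equation}\label{lead}
\lim_{\tau\to-\infty}\frac{\vp_n^2}{2\lambda\,(2y)^{2\lambda}}=\frac{(n+\ell)!}{(n-\ell-1)!\,((2\ell+1)!)^2}.
\end{equation}
Let $\cG$ be the set of $\nu\in\mathbb C$ such that $|\nu-n|\geq\frac18$ for all integers $n>\ell$.

\begin{lemma}\label{res}
Unless $\nu$ is an integer greater than $\ell$, the map $H_\nu:\cQ\to\cQ^*$ is invertible, and
\begin{equation}\label{sturm}
H_\nu^{-1}=\sum_{n>\ell}\frac{\vp_n\otimes\vp_n}{2\lambda\,(n-\nu)} .
\end{equation}
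For $\nu\in\cG$ we have $\|H_\nu^{-1}\|\les1/\ell$.
\end{lemma}

\begin{proof}
The form of $H_0$ is an inner product on $\cQ$. Since $H_0\vp_n=2ny\vp_n$, the functions $(2n\lambda)^{-1/2}\vp_n$ are an orthonormal basis for it. In this basis the form of $H_\nu$ is diagonal with entries $1-\nu/n$. This proves the Sturmian expansion \eqref{sturm}.

Let $\nu\in\cG$, and choose $\nu'\in\mathbb Z+\frac12$ with $|\nu'-\Re\nu|\leq\frac12$. By \eqref{morse}, the spectrum of $H_{\nu'}$ has distance at least $\ell$ from $0$, so $\|H_{\nu'}^{-1}\|\leq1/\ell$. Also $|n-\nu'|\leq5|n-\nu|$ for $n>\ell$. Since $\|\vp_n\|=1$,
\[
\|H_\nu^{-1}-H_{\nu'}^{-1}\|\leq\frac1{2\lambda}\sum_{n>\ell}\frac{|\nu-\nu'|}{|n-\nu|\,|n-\nu'|}\les\frac{1+|\Im\nu|}{\ell}.
\]
This proves the bound for $|\Im\nu|\leq1$. In the half-planes $\pm\Im\nu\geq1$ the function $H_\nu^{-1}$ is holomorphic and grows at most linearly, so the Phragm\'en--Lindel\"of principle gives the bound there.
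\end{proof}

To pass from $L^2$ estimates to multiplicative ones, we need to know that the first lobe of $\vp_n$ is not too small. The inner turning point is comparable to $\bar y=\lambda^2/n$. Let $\tau_0=\log(\bar y/8)$, and let $\tau_*$ be the first critical point of $\vp_n$. Thus $\vp_n$ and $\vp_n'$ are positive on $(-\infty,\tau_*)$.

\begin{lemma}\label{shape}
For all $n>\ell\geq1$, the function $\vp=\vp_n$ has the following properties.
\begin{enumerate}
\item[(a)] $\vp'/\vp\geq\frac34\lambda$ on $(-\infty,\tau_0]$, and $\bar y/8\leq e^{\tau_*}\leq36\bar y$.
\item[(b)] $\int y^{-1}\vp^2=n/(\ell(\ell+1))$ and $\int y^{-2}\vp^2\les\bar y^{-2}$.
\item[(c)] $\int_{\tau_*-1}^{\tau_*}\vp^2\gtrsim\ell^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\vp''=Q\vp$ with $Q=\lambda^2-2ny+y^2$.

(a) For $\tau\leq\tau_0$ we have $Q\geq\frac34\lambda^2$. The function $\vp'/\vp$ tends to $\lambda$ at $-\infty$, and its Riccati equation prevents it from crossing $\frac34\lambda$ before $\tau_0$. At $\tau_*$ we must have $Q\leq0$, so $e^{\tau_*}\leq2n$. This suffices if $n\leq18\bar y$. Otherwise $Q\leq-\lambda^2$ for $2\bar y\leq y\leq18\bar y$. This $\tau$-interval has length $\log9>\pi/\lambda$, so $\vp$ vanishes in it by Sturm comparison.

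(b) The function $u=y^{1/2}\vp$ solves $u_{yy}=(1-2n/y+\ell(\ell+1)/y^2)u$. Multiplying by $u_y$ and integrating in $y$ gives the identity. Since $\frac34\lambda\geq\frac98$, part (a) implies
\begin{equation}\label{tail}
\vp(\tau)^2\leq\vp(\tau')^2e^{\frac94(\tau-\tau')},\qquad\tau\leq\tau'\leq\tau_0 .
\end{equation}
By monotonicity, $\vp(\tau_0-1)^2\leq\|\vp\|^2=1$. The bound in (b) follows from \eqref{tail} with $\tau'=\tau_0-1$.

(c) Put $\vp_*=\vp(\tau_*)$. We claim that $|\vp|\leq\vp_*$ for $y\leq n$. This is clear for $\tau\leq\tau_*$. The point $\tau_*$ lies strictly beyond the first zero of $Q$, because $\vp$ is convex up to that zero. Hence $Q<0$ and $Q'\leq0$ on the remaining range $e^{\tau_*}\leq y\leq n$. There the function $\vp^2-(\vp')^2/Q$ has derivative $Q'(\vp'/Q)^2\leq0$, and the claim follows. Combining it with (b), \eqref{tail} and $n\geq\ell+1$, we get
\[
\frac{n}{\ell(\ell+1)^2}\leq\frac n{\ell(\ell+1)}-\frac1n\leq\int_{y\leq n}y^{-1}\vp^2\les\frac{\vp_*^2}{\bar y}.
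\]
Thus $\vp_*^2\gtrsim1/\ell$. By (a), $\vp''\geq-72\lambda^2\vp_*$ to the left of $\tau_*$. Therefore $\vp\geq\vp_*/2$ on $[\tau_*-1/(9\lambda),\tau_*]$, which proves (c).
\end{proof}

\subsection{The perturbed Green's function}
Given an admissible $\rho$, define
\[
y_1=e^{\tau_1}=|\kappa|\rho,\qquad w(\tau)=\mathbf 1_{\{\tau>\tau_1\}}W(e^\tau/\kappa),\qquad H=H_\nu+w .
\]
To the right of $\tau_1$, the equation $Hv=0$ is exactly \eqref{langer}. By Lemma~\ref{LG} and \eqref{adm},
\begin{equation}\label{wb}
\|w\|_\infty\les\ell^2/\rho^2\leq\mu,\qquad\qquad y^2+|\nu|y\les\mu\ell^2\quad\text{for }\tau\leq\tau_1+2 .
\end{equation}
Let $\Phi=y^\lambda(1+O(y))$ be the solution of $H_\nu\Phi=0$ that decays at $-\infty$. It is a multiple of $y^{-1/2}M_{\nu,\lambda}(2y)$, where $M_{\nu,\lambda}$ is the Whittaker function, and it is entire in $\nu$. The function $D=\Phi'/\Phi-\lambda$ solves $D'=y^2-2\nu y-(2\lambda+D)D$. Hence \eqref{damp} gives
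\begin{equation}\label{Phi}
\Phi\neq0,\qquad|\Phi'/\Phi-\lambda|\les(y^2+|\nu|y)/\ell\les\mu\ell\qquad\text{for }\tau\leq\tau_1 .
\end{equation}
Let $\delta_1\in\cQ^*$ be the Dirac mass at $\tau_1$. When $H$ is invertible, we put $G=(H^{-1}\delta_1)(\tau_1)$.

\begin{lemma}\label{green}
If $\nu\in\cG$, then $H$ is invertible and $|G|\les1/\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{res} and \eqref{wb}, $H^{-1}=(1+H_\nu^{-1}w)^{-1}H_\nu^{-1}$ exists and $\|H^{-1}\|\les1/\ell$. Let $\widetilde H$ be obtained from $H$ by replacing its potential with $\lambda^2$ for $\tau>\tau_1+2$. The potential of $\widetilde H$ is bounded and has real part at least $\lambda^2/2$. So $g=\widetilde H^{-1}\delta_1$ exists in $H^1$ and satisfies
\[
\|g'\|^2+\tfrac12\lambda^2\|g\|^2\leq|g(\tau_1)|\leq\|g\|^{1/2}\|g'\|^{1/2}.
\]
This gives $|g(\tau_1)|+\|g'\|^2+\lambda^2\|g\|^2\les1/\ell$. Let $\zeta$ be a translate of a fixed smooth cutoff, equal to $1$ for $\tau\leq\tau_1+1$ and to $0$ for $\tau\geq\tau_1+2$. Then $H(\zeta g)=\delta_1+g_1$, where $g_1=-2\zeta'g'-\zeta''g$ and $\|g_1\|\les1$. Since $H$ equals its transpose,
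\[
G=g(\tau_1)-\int g_1\,H^{-1}\delta_1=g(\tau_1)-\int g_1\zeta g+\int g_1\,H^{-1}g_1 .
\]
Each term is $O(1/\ell)$.
\end{proof}

We now fix $n>\ell$ and work on the disc $\D=\{|\nu-n|\leq\frac14\}$, with $\nu$ as the independent parameter. The equation $\nu\kappa=\mu^2-2\kappa^2$ has exactly one root with $|\kappa|\leq2\mu$. This root and the corresponding frequency with $\Re\omega>0$ are
\begin{equation}\label{param}
\kappa=\frac{\mu^2}\nu\Big(1-\frac{2\mu^2}{\nu^2}+O\Big(\frac{\mu^4}{n^4}\Big)\Big),\qquad
\omega=\mu\Big(1-\frac{\mu^2}{2\nu^2}+\frac{15\mu^4}{8\nu^4}+O\Big(\frac{\mu^6}{n^6}\Big)\Big).
\end{equation}
The expressions in parentheses are convergent power series in $\mu^2/\nu^2$ with real coefficients. In particular
\begin{equation}\label{dom}
\frac{d\omega}{d\nu}=\frac{\mu^3}{\nu^3}\,(1+O(\mu^2)).
\end{equation}
This derivative has positive real part on $\D$, so $\Im\omega$ and $\Im\nu$ have the same sign. We keep the matching point $y_1$ fixed as $\nu$ varies:
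\begin{equation}\label{y1}
y_1=\frac{\ell\mu}n,\qquad\rho=\frac{y_1}{|\kappa|}=\frac\ell\mu\,\frac{|\nu|}n\,\Big(1+O\Big(\frac{\mu^2}{n^2}\Big)\Big).
\end{equation}
Then $\rho$ is admissible, and the hypotheses of Proposition~\ref{amp} hold for real $\nu\in\D$. The potential $w$ is holomorphic in $\nu$, real for real $\nu$, and satisfies $\|w\|_\infty\les\mu^2$.

\begin{prop}\label{pole}
The operator $H$ is invertible for all $\nu\in\D$ except one real point $\nu_*$, and
\[
G(\nu)=\frac{A}{\nu_*-\nu}+G_0(\nu).
\]
The function $G_0$ is holomorphic on $\D$, real on the real axis, and $O(1/\ell)$. The number $A$ is positive, and
\begin{align}
\nu_*&=n-\frac{6\mu^2}{2\ell+1}+\frac{4am\mu^3}{\ell(\ell+1)(2\ell+1)}+O(\mu^4),\label{nustar}\\
A&=\frac{(n+\ell)!\,(2y_1)^{2\ell+1}}{(n-\ell-1)!\,((2\ell+1)!)^2}\,(1+O(\mu))\les\frac{\mu^3}{\ell}.\label{A}
\end{align}
\end{prop}

\begin{proof}
\emph{The pole.} Write $\vp=\vp_n$ and $H_\nu^{-1}=T_\nu+\vp\otimes\vp/(2\lambda(n-\nu))$. By Lemma~\ref{res} and the maximum principle, $T_\nu$ is holomorphic on $\D$ and $\|T_\nu\|\les1/\ell$. Define
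\[
\psi_\nu=(1+T_\nu w)^{-1}\vp,\qquad d(\nu)=2\lambda(n-\nu)+\int w\,\vp\,\psi_\nu .
\]
Then $\psi_\nu\in\cQ$ and $\|\psi_\nu-\vp\|\les\mu^2/\ell$. Where $d\neq0$, the inversion formula for a rank-one perturbation gives
\begin{equation}\label{rankone}
H^{-1}=(1+T_\nu w)^{-1}T_\nu+\frac{\psi_\nu\otimes\psi_\nu}{d(\nu)}
\end{equation}
as a map from $\cQ^*$ to $\cQ$. We have $d=2\lambda(n-\nu)+O(\mu^2)$, so $d$ has exactly one zero $\nu_*$ in $\D$ by Rouch\'e's theorem. The zero is real because $d$ is real on the real axis. Moreover $|\nu_*-n|\les\mu^2/\ell$, and Cauchy's estimate gives $\partial_\nu d(\nu_*)=-2\lambda+O(\mu^2)$. Taking residues in \eqref{rankone}, we see that the real function $\psi=\psi_{\nu_*}$ solves $H\psi=0$ at $\nu=\nu_*$, and that
\begin{equation}\label{Apsi}
A=-\frac{\psi(\tau_1)^2}{\partial_\nu d(\nu_*)}=\frac{\psi(\tau_1)^2}{2\lambda}\,(1+O(\mu^2)).
\end{equation}

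\emph{Its position.} Take $\nu=\nu_*$ and $x=y/\kappa$. Then
\[
w=-6\mu^2+\frac{4am\mu}x+O\Big(\mu^4+\frac{\ell^2}{x^2}\Big)\qquad\text{for all }\tau\in\R .
\]
For $x>\rho$ this follows from \eqref{W} and \eqref{param}. For $x\leq\rho$ we have $w=0$, and both explicit terms are $O(\ell^2/x^2)$. Since $\kappa n=\mu^2(1+O(\mu^2))$, Lemma~\ref{shape}(b) gives
\[
2\lambda(\nu_*-n)=\int w\vp^2+O(\mu^4)=-6\mu^2+\frac{4am\mu^3}{\ell(\ell+1)}+O(\mu^4).
\]
This proves \eqref{nustar}.

\emph{Its residue.} We compare $\psi$ with $\vp$ multiplicatively. To the left of $\tau_1$, $\psi$ is a nonzero multiple of $\Phi$. So $z=\psi'/\psi-\vp'/\vp$ tends to $0$ at $-\infty$, and it solves
\[
z'=w-2(\nu_*-n)y-\Big(\frac{2\vp'}{\vp}+z\Big)z .
\]
For $\tau\leq\tau_*$ we have $y\leq36\bar y\les\ell$, so the source term is $O(\mu^2)$. By Lemma~\ref{shape}(a) and \eqref{damp}, $|z|\les\mu^2/\ell$ on $(-\infty,\tau_0]$. The interval $[\tau_0,\tau_*]$ has bounded length and $\vp'/\vp\geq0$ on it, so $|z|\les\mu^2$ there. Since $1\leq\tau_0-\tau_1\les\log(\ell/\mu)$, we obtain
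\[
\int_{\tau_1}^{\tau_*}|z|\les\mu^2\Big(1+\frac{\log(\ell/\mu)}\ell\Big)\les\mu .
\]
Thus $\psi/\vp$ is constant on $[\tau_1,\tau_*]$ up to a factor $1+O(\mu)$. On the other hand, $\|\psi-\vp\|\les\mu^2/\ell$ and Lemma~\ref{shape}(c) show that $|\psi/\vp-1|\les\mu^2$ at some point of $[\tau_*-1,\tau_*]$. Therefore $\psi(\tau_1)=\vp(\tau_1)(1+O(\mu))$.

Integrating \eqref{Phi} with $\nu=n$, and using $ny_1=\ell\mu$, we see that $y^{-\lambda}\vp$ changes by a factor $1+O(\mu)$ between $-\infty$ and $\tau_1$. The formula in \eqref{A} now follows from \eqref{lead} and \eqref{Apsi}. The upper bound in \eqref{A} follows from
\begin{equation}\label{fact}
\frac{(n+\ell)!}{(n-\ell-1)!}=n\prod_{j=1}^\ell(n^2-j^2)\leq n^{2\ell+1}
\end{equation}
and $(2\ell)^{2\ell+1}\leq e^{2\ell}(2\ell+1)!$.

Finally, Lemma~\ref{green} and \eqref{A} give $|G_0|\les1/\ell$ on $\partial\D$. The maximum principle extends this bound to $\D$.
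\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{sec:proof}

By Proposition~\ref{apriori} and the discussion in Section~\ref{overview}, there are no growing modes with $m=0$. A growing mode with $m\geq1$ satisfies \eqref{small} and $\Re\omega>0$, and has $\Lambda=\Lambda_\ell$ for a unique $\ell\geq m$. For given $(\omega,\ell,m)$ the mode is unique up to a constant factor. We therefore fix $1\leq m\leq\ell$ and look for all such $\omega$ for which $h$ decays.

\subsection{The connection problem}
For $\Im\omega\geq0$ and admissible $\rho$, let
\[
\eps=\eta(y_1/\kappa)-\frac{\Phi'}{\Phi}(\tau_1).
\]
The point $y_1/\kappa$ has modulus $\rho$ and positive real part. So \eqref{eta} and \eqref{Phi} give
\begin{equation}\label{epsb}
|\eps|\les\ell/\rho+\mu\ell .
\end{equation}

\begin{lemma}\label{conn}
Suppose that $\Im\omega>0$ and that $H$ is invertible. Then $h$ decays at infinity if and only if $1+\eps G=0$.
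\end{lemma}

\begin{proof}
Let $v$ be as in Corollary~\ref{data}. Define $u(\tau)=v(e^\tau/\kappa)/v(y_1/\kappa)$ for $\tau\geq\tau_1$, and $u=\Phi/\Phi(\tau_1)$ for $\tau\leq\tau_1$. Then $u(\tau_1)=1$, and $Hu=-\eps\delta_1$ in the sense of distributions. If $h$ decays, then $u\in\cQ$. Hence $u=-\eps H^{-1}\delta_1$, and evaluation at $\tau_1$ gives $1+\eps G=0$.

Conversely, suppose that $1+\eps G=0$. The function $-\eps H^{-1}\delta_1\in\cQ$ equals $1$ at $\tau_1$ and is a multiple of $\Phi$ to the left of $\tau_1$. So it agrees with $u$ there. Both functions solve the same equation on $\R$, so they agree everywhere. Thus $u\in\cQ$, and $h$ decays.
\end{proof}

\begin{lemma}\label{loc}
Every growing mode satisfies $|\nu-n|<\frac18$ for some integer $n>\ell$.
\end{lemma}

\begin{proof}
The radius $\rho=\ell\mu^{-1/2}$ is admissible by \eqref{small}. If $\nu\in\cG$, then Lemma~\ref{green} and \eqref{epsb} give $|\eps G|\les\mu^{1/2}$. By Lemma~\ref{conn}, there is no mode.
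\end{proof}

\subsection{The frequencies}
Fix $n>\ell$, use the parametrization \eqref{param}, and choose $y_1$ as in \eqref{y1}. Let $\D_+=\D\cap\{\Im\nu\geq0\}$ and
\[
\sigma=\frac{am}{c_{\ell m}}\Big(\frac\mu\ell\Big)^{2\ell+1}.
\]

\begin{prop}\label{root}
Exactly one point $\nu_0\in\D$ corresponds to a growing mode. It satisfies
\[
|\nu_0-\nu_*|\les\mu^4,\qquad\Im\nu_0=A\sigma\,(1+O(\mu)).
\]
\end{prop}

\begin{proof}
The function $\eps$ is continuous on $\D_+$ and holomorphic in its interior. By \eqref{epsb} it is $O(\mu\ell)$, so $\eps G_0=O(\mu)$. Put $f=\eps/(1+\eps G_0)$. By Lemma~\ref{conn} and Proposition~\ref{pole}, the growing modes correspond to the solutions of
\begin{equation}\label{scalar}
\nu-\nu_*-Af(\nu)=0,\qquad\Im\nu>0 .
\end{equation}
We have $|f|\les\mu\ell$, and hence $|Af|\les\mu^4$.

For real $\nu$, both $\Phi$ and $G_0$ are real. By \eqref{flux}, \eqref{y1} and $2\ell+1<2n$,
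\begin{equation}\label{diam}
\Im f(\nu)=\frac{\Im\eta(\rho)}{|1+\eps G_0|^2}=\sigma\Big(\frac n\nu\Big)^{2\ell+1}(1+O(\mu))>0,\qquad\nu\in\D\cap\R .
\end{equation}
Compare the left side of \eqref{scalar} with $\nu-\nu_*-\frac i{16}$. On the diameter of $\D_+$ both functions have negative imaginary part. On the semicircle both differ from $\nu-n$ by less than $\frac14$. The linear homotopy between them therefore has no zeros on $\partial\D_+$. By the argument principle, \eqref{scalar} has exactly one solution $\nu_0$. It satisfies $|\nu_0-\nu_*|\les\mu^4$, and so $|\nu_0-n|\les\mu^2$.

It remains to evaluate $\Im\nu_0=A\Im f(\nu_0)$. On the diameter, \eqref{diam} gives
\[
|\Im f-\sigma|\les\sigma\big(\mu+|\nu-n|\big)\les\sigma\big(\mu+\mu^{-1}(\nu-n)^2\big).
\]
It also gives $\sigma\les|f(n)|\les\mu\ell$. Let $\Omega$ be the harmonic measure of the semicircle in $\D_+$. By reflection across the diameter, $\Omega(\nu)\les\Im\nu$ for $|\nu-n|\leq\frac18$. For suitable constants $C_1$ and $C_2$, the maximum principle for bounded harmonic functions yields
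\[
|\Im f(\nu)-\sigma|\leq C_1\sigma\Big(\mu+\mu^{-1}\Re\big[(\nu-n)^2\big]\Big)+C_2\,\ell\,\Omega(\nu)
\]
in the interior of $\D_+$. At $\nu_0$ we conclude that
\[
\Im\nu_0=A\sigma\,(1+O(\mu))+O(A\ell\Im\nu_0).
\]
The last term can be absorbed, because $A\ell\les\mu^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Lemma~\ref{loc} and Proposition~\ref{root} give exactly one growing mode for each $n>\ell$, and no others. Inserting \eqref{nustar} and $\nu_0=\nu_*+O(\mu^4)$ into \eqref{param} gives \eqref{levels}. Integrating \eqref{dom} from $\Re\nu_0$ to $\nu_0$ gives
\[
\Im\omega=\frac{\mu^3}{n^3}\,A\sigma\,(1+O(\mu)).
\]
By \eqref{A} and \eqref{y1}, the matching radius cancels from $A\sigma$, and we are left with
\[
\Im\omega=\frac{\mu^3}{n^3}\,\frac{am}{c_{\ell m}}\,\frac{(n+\ell)!}{(n-\ell-1)!\,((2\ell+1)!)^2}\Big(\frac{2\mu^2}{n}\Big)^{2\ell+1}(1+O(\mu)).
\]
With the value of $c_{\ell m}$ from Proposition~\ref{amp}, this is \eqref{rate}.
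\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $\ell=m=1$, formula \eqref{gamma} reads $\gamma_{n11}=\frac{2\chi}9(n^2-1)n^{-5}$. Hence $\gamma_{211}=\chi/48$, and $\gamma_{n11}\leq\frac12\gamma_{211}$ for $n\geq3$. For $\ell\geq2$, the product in \eqref{gamma} is at most $\ell^{2\ell}\leq((2\ell)!/\ell!)^2$. Together with \eqref{fact}, this gives $\gamma_{n\ell m}\leq\ell\,2^{4\ell+1}/((2\ell+1)!)^2\leq1$. All modes with $\ell\geq2$ therefore have $M\Im\omega\les\alpha^{13}$. Since the error in \eqref{rate} is uniform, the corollary follows.
\end{proof}

\appendix

\section{Location of the unstable frequencies}

Here we prove the a priori bound used above. It needs no smallness of $\mu$. We apply Whiting's transform \cite{Wh}, written as a Fourier--Laplace transform; compare \cite{CT,PV}. The mass destroys Whiting's positivity in general, as it must, but we show that the positivity survives outside a disc in the $\omega^2$-plane.

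\begin{prop}\label{apriori}
Let $0<a<1$ and $\mu>0$. Every growing mode satisfies
\[
m\Re\omega>0,\qquad|\omega^2-\mu^2|<\tfrac32\mu^2 .
\]
In particular, \eqref{small} holds.
\end{prop}

\begin{proof}
Testing \eqref{ang} against $\bar S\sin\theta$ gives
\begin{equation}\label{Lam}
\Lambda=\Lambda_*+c\,a^2\kappa^2,\qquad\text{with }\Lambda_*\geq0\text{ and }0\leq c\leq1 .
\end{equation}
The exponent in \eqref{hor} has positive real part, and $R$ decays exponentially at infinity. We may therefore integrate by parts in \eqref{rad} to get
\[
\int_b^\infty\Big(\Delta|R'|^2+\frac V\Delta|R|^2\Big)dx=0 .
\]
Dividing the imaginary part by $2\Im\omega$, we find
\[
\Re\omega\int_b^\infty\Big(r^2+2r+ca^2+\frac{4r^2}\Delta\Big)|R|^2\,dx=2am\int_b^\infty\frac r\Delta|R|^2\,dx .
\]
So either $m\Re\omega>0$ or $m=\Re\omega=0$. In the second case $V>0$, which is impossible. This proves the first assertion.

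By conjugation we may now assume $\Re\omega>0$. Then $k=i\kappa$ satisfies $k^2=\omega^2-\mu^2$ and $\vartheta=\arg k\in(0,\pi/2)$. Set $u=\exp(-i\int K/\Delta\,dx)\,R$. Equation \eqref{rad} becomes
\[
(\Delta u')'+2iKu'+2i\omega u+\big(k^2x^2+2Zx+k^2+2\omega^2-\Lambda\big)u=0 .
\]
Near $b$, the function $u$ is $(x-b)^{-iK_+/b}$ times an analytic function. Thus $u'$ is integrable there, and $u$ and $\Delta u'$ vanish at $b$. At infinity $u$ decays exponentially. Define
\[
\hat u(s)=\int_b^\infty e^{iksx}u(x)\,dx,\qquad s>0 .
\]
This function is analytic, and $\hat u$ and $\hat u'$ are $O(e^{-bs\Im k})$ as $s\to\infty$, with constants depending on the mode. No boundary terms arise when we transform the equation, so $\partial_x$ becomes $-iks$ and $x$ becomes $(ik)^{-1}\partial_s$. With $B(s)=2\omega s+Z/k$, the result is
\[
\big((s^2-1)\hat u'\big)'-2iB\hat u'-iB'\hat u+\big(b^2k^2s^2+2K_0ks+k^2+2\omega^2-\Lambda\big)\hat u=0 .
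\]
For $s>1$ put $F=\exp(-i\int B/(s^2-1)\,ds)\,\hat u$. Using \eqref{Lam} and $\omega^2=k^2+\mu^2$, we obtain
\begin{equation}\label{dual}
\frac1k\big((s^2-1)F'\big)'+UF=0,
\end{equation}
where
\[
U=\frac{B^2}{k(s^2-1)}+(b^2s^2+ca^2)k+2K_0s+\Big(3k+\frac{2\mu^2}k\Big)-\frac{\Lambda_*}k .
\]

Suppose that $|k|^2\geq\frac32\mu^2$. We claim that $\omega$ and $Z/k=2k+\mu^2/k$ lie in the sector $\vartheta/2\leq\arg\leq\vartheta$. The number $\omega^2=k^2+\mu^2$ is a sum of two terms with arguments $2\vartheta$ and $0$, of which the first is the larger. So $\vartheta\leq\arg\omega^2\leq2\vartheta$. The number $Z/k$ lies in the first quadrant, and
\[
\tan\arg\frac Zk=\frac{2|k|^2-\mu^2}{2|k|^2+\mu^2}\tan\vartheta\in\big[\tfrac12\tan\vartheta,\ \tan\vartheta\big].
\]
Since $\frac12\tan\vartheta\geq\tan(\vartheta/2)$, the claim holds. The sector is a convex cone, so it contains $B(s)$ for all $s\geq1$.

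This has two consequences. First, $\Im(B^2/k)\geq0$. The other terms of $U$ also have nonnegative imaginary parts, and $\Im K_0>0$. Hence $\Im U>0$. Second, $\Im B(1)>0$. Near $s=1$, the function $F$ is $(s-1)^{-iB(1)/2}$ times an analytic function, and the exponent has positive real part. At infinity $F$ and $F'$ decay exponentially. We may therefore multiply \eqref{dual} by $\bar F$ and integrate by parts without boundary terms. The imaginary part is
\[
\int_1^\infty\Big(\frac{\Im k}{|k|^2}(s^2-1)|F'|^2+\Im U\,|F|^2\Big)ds=0 .
\]
Thus $\hat u=0$ on $(1,\infty)$. By analyticity and the injectivity of the Fourier transform, $u=0$. This contradicts $R\neq0$.
\end{proof}

\end{document}
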